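\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm,enumerate}

\newcommand{\cut}[1]{\mathrm{cutdom}(#1)}
\newcommand{\cuttwo}[1]{\mathrm{cutdom}_2(#1)}
\newcommand{\subtour}[1]{\mathrm{subtour}(#1)}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\inp}[2]{\langle #1, #2\rangle}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\sm}{\smallsetminus}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim*}{Claim}

\title[The subtour polyhedron and its integer hull]{The subtour elimination polyhedron is within $40/27$ of its integer hull}
\author{Claude}
\date{Autonomous unpublished manuscript}

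\begin{document}

\begin{abstract}
The integer points of the subtour elimination polyhedron of a graph are its $2$-edge-connected spanning multisubgraphs. Conforti, Fiorini and Pashkovich determined when this polyhedron is integral. For arbitrary graphs, the classical upper bound of $3/2$ on its integrality gap has been lowered in the literature by about $10^{-34}$. We prove that the gap is at most $40/27<1.482$, and give a corresponding randomized approximation algorithm. Equivalently, integer inequalities with right-hand side $2$ describe the cut dominant of every graph up to a factor $40/27$. We also improve the bounds for $3$-, $4$- and $5$-edge-connected multisubgraphs. The proof combines a determinantal estimate for the cuts shared by two random spanning trees with a rounding theorem for $3$-edge-connected graphs that contain two disjoint spanning trees.
\end{abstract}

\maketitle

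\section{Introduction}

Graphs are finite and undirected and may have parallel edges. Loops, including those created by contraction, are discarded. For a graph $G=(V,E)$ and $S\subseteq V$, we write $\overline S:=V\sm S$. We denote by $E(S)$ the set of edges inside $S$, by $\delta(S)$ the set of edges between $S$ and $\overline S$, and by $G/S$ the graph in which $S$ is shrunk to one node. For $x\in\R^E$ and $F\subseteq E$ we put $x(F):=\sum_{e\in F}x(e)$, and $\chi^F$ is the characteristic vector of $F$. A graph with one node is considered $k$-edge-connected for all $k$. In this introduction $G$ is connected and $|V|\ge2$.

\subsection{Cut dominant}

The \emph{cut dominant} of $G$ is
\[
\cut{G}:=\conv\{\chi^{\delta(S)}\mid\varnothing\ne S\subsetneq V\}+\R^E_+\,.
\]
Its facets can have exponentially large coefficients, and no explicit list of them is known. Let $\cuttwo{G}$ be the relaxation defined by nonnegativity and by all valid inequalities $\inp{h}{y}\ge2$ with $h\in\Z^E_+$. Conforti, Fiorini and Pashkovich determined when nothing is lost in this relaxation. Their two obstructions are the triangular \emph{prism} and the \emph{pyramid}, which is $K_4$ with the three edges at one node subdivided.

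\begin{thm}[\cite{CFP}]\label{thm:CFP}
The equality $\cuttwo{G}=\cut{G}$ holds exactly when neither the prism nor the pyramid is a minor of $G$.
\end{thm}

These graphs have bounded tree-width. We ask how much can be lost on an arbitrary graph. By polarity, this is a well-known question in network design.

\subsection{Subtour elimination polyhedron}

Let
\[
\subtour{G}:=\{x\in\R^E_+\mid x(\delta(S))\ge2\ \text{ for all }\varnothing\ne S\subsetneq V\}\,.
\]
Thus $x\in\subtour{G}$ if and only if $\inp{x}{y}\ge2$ is valid for $\cut{G}$, and Theorem~\ref{thm:CFP} characterizes the graphs for which $\subtour{G}$ is integral. Given costs $w\in\R^E_+$, put
\[
\LP:=\min\{\inp{w}{x}\mid x\in\subtour{G}\}\,.
\]
The \emph{$k$-edge-connected spanning multisubgraph problem} ($k$-ECSM) asks for a cheapest $x\in\Z^E_+$ with $x(\delta(S))\ge k$ for all $\varnothing\ne S\subsetneq V$. Its linear relaxation has value $\frac k2\LP$. The \emph{integrality gap} $\alpha_k$ is the least number such that the optimum is at most $\alpha_k\cdot\frac k2\LP$ for all $G$ and $w$. In particular, $\alpha_2$ compares $\subtour{G}$ with its integer hull.

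The factor $3/2$ for $2$-ECSM goes back to Wolsey~\cite{Wolsey} and to Frederickson and J\'aJ\'a~\cite{FJ}. The four-thirds conjecture for the traveling salesman problem would give $\alpha_2\le4/3$. Alexander, Boyd and Elliott-Magwood~\cite{ABE} showed that $\alpha_2\ge6/5$ and conjectured equality. To our knowledge, the only published progress on the general upper bound comes from the traveling salesman problem: Karlin, Klein and Oveis Gharan~\cite{KKO} proved the bound $3/2-10^{-36}$, and Gurvits, Klein and Leake~\cite{GKL} raised the saving to $10^{-34}$.

\begin{thm}[Main Theorem]\label{thm:main}
For every connected graph $G$ and every $x\in\subtour{G}$, the point $\frac{40}{27}x$ is a convex combination of integer points of $\subtour{G}$. That is, $\alpha_2\le40/27$.

Moreover, given $\varepsilon>0$, a randomized algorithm finds a $2$-edge-connected spanning multisubgraph of expected cost at most $(1+\varepsilon)\frac{40}{27}\LP$, in expected time polynomial in the input size and $1/\varepsilon$.
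\end{thm}

\begin{cor}\label{cor:cutdom}
Every connected graph $G$ satisfies
\[
\tfrac{40}{27}\,\cuttwo{G}\subseteq\cut{G}\subseteq\cuttwo{G}\,.
\]
\end{cor}

The method also applies to the next values of $k$. Apart from savings of order $10^{-34}$, the best published bounds were $\alpha_3\le5/3$, $\alpha_4\le3/2$ and $\alpha_5\le8/5$, see~\cite{GB}.

\begin{thm}\label{thm:higher}
We have $\alpha_3\le40/27$, $\alpha_4\le49/36$ and $\alpha_5\le22/15$. Each bound is achieved up to a factor $1+\varepsilon$ by a randomized algorithm as in Theorem~\ref{thm:main}.
\end{thm}

The algorithm for $k=2$ has three steps. It draws two independent random spanning trees from an optimal fractional solution. It adds a cheapest edge to every cut that both trees cross only once. It then discards each edge of the resulting graph with probability $1/3$, in a correlated way. The next two theorems govern the second and third steps.

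Given positive edge weights $\lambda$, a \emph{$\lambda$-tree} is a random spanning tree $T$ drawn with probability proportional to $\prod_{e\in T}\lambda(e)$.

\begin{thm}\label{thm:shared}
Let $T_1,T_2$ be independent $\lambda$-trees of the complete graph on a node set $W$. Let $R\subseteq W$ with $|R|\ge2$, and assume that every node outside $R$ has expected degree at least $2$ in $T_1$. Call a nonempty set $S\subseteq W\sm R$ \emph{shared} if $|T_1\cap\delta(S)|=|T_2\cap\delta(S)|=1$. Then, for all nonnegative costs $w$,
\[
\Ex\sum_{S\text{ shared}}\ \min_{e\in\delta(S)}w(e)\ \le\ \frac29\,\Ex\,w(T_1)\,.
\]
\end{thm}

\begin{thm}\label{thm:cover}
Let $D$ be a $3$-edge-connected graph that contains two edge-disjoint spanning trees. Then $D$ has a random $2$-edge-connected spanning subgraph that contains each edge with probability exactly $2/3$. It can be sampled in expected polynomial time.
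\end{thm}

The constant of Theorem~\ref{thm:main} arises as $\frac23\,(2+\frac29)=\frac{40}{27}$. Theorem~\ref{thm:shared} with $1/\eu$ in place of $2/9$ is easy, because a fixed cut is crossed exactly once with probability at most $1/\eu$. However, only a constant below $1/4$ leads to a bound below $3/2$.

\subsection{Other related work}

Carr and Ravi~\cite{CR} proved the bound $4/3$ for instances whose metric closure has a half-integral optimum with all degrees equal to $2$. Their key statement is the existence part of Theorem~\ref{thm:cover} for a $4$-regular $4$-edge-connected graph minus one edge. Boyd et al.~\cite{Boyd+} simplified the proof and made it algorithmic. Our reduction at nodes of degree $3$ is the one used in these two papers. Gluing convex combinations along small cuts is also a standard tool, see~\cite{CR,BL}. For unit costs, Seb\H{o} and Vygen~\cite{SV} proved the bound $4/3$.

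Rounding with $\lambda$-trees was introduced by Asadpour et al.~\cite{AGMOS}. The idea of taking a union of independent $\lambda$-trees and repairing its deficient cuts is due to Karlin, Klein, Oveis Gharan and Zhang~\cite{KKOZ}, who obtained $\alpha_k\le1+5.06/\sqrt k$. Iterative relaxation later gave $\alpha_k\le1+10/k$~\cite{HKZ}, and then $1+2/k$ for even $k$ and $1+3/k$ for odd $k$~\cite{KS,Nutov}. These bounds improve on the classical ones only for $k\ge6$. Together with our results, they show that $\alpha_k\le40/27$ for every $k\ge2$. Recently Fu, Klein and Koh~\cite{FKK} proved that a fractionally $3$-edge-connected vector in $[0,1]^E$ is a convex combination of $2$-edge-connected subgraphs, which is a version of the bound $3/2$ without repeated edges.

\subsection{Outline}

Section~\ref{sec:general} collects determinantal formulas for $\lambda$-trees.

In Section~\ref{sec:shared} we prove Theorem~\ref{thm:shared}. For an edge $e$, we consider two trees conditioned to contain $e$. On each side of $e$ there is a unique maximal node set that is connected in both trees. We give a sufficient condition for a set to be this maximal set, and the probability of the condition is a determinant. This yields a packing inequality for the cuts through $e$. No structure theory of near-minimum cuts is needed.

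In Section~\ref{sec:cover} we prove Theorem~\ref{thm:cover}, by showing that a smallest counterexample consists of a cycle attached to a tree with doubled edges. This section is independent of the previous two.

Section~\ref{sec:gaps} derives Theorems~\ref{thm:main} and~\ref{thm:higher} and Corollary~\ref{cor:cutdom}. Section~\ref{sec:concluding} discusses what remains open.

\section{General properties of random spanning trees}\label{sec:general}

In this section and the next, $G=(W,E)$ is a simple complete graph with positive weights $\lambda$. Trees are identified with their edge sets, and $T[S]$ is the subgraph of $T$ induced by $S$. For a square matrix $K$, we denote by $K[A]$ the principal submatrix indexed by $A$. We use two standard facts, see~\cite[Chapter~4]{LP}.

\begin{rem}\label{rem:condition}
Let $T$ be a $\lambda$-tree of $G$ and $\varnothing\ne U\subsetneq W$. Conditioned on $T[U]$ being connected, $T\sm E(U)$ is a $\lambda$-tree of $G/U$ and is independent of $T[U]$. By Rayleigh monotonicity, this conditioning does not increase $\Prob(e\in T)$ for any $e\notin E(U)$.
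\end{rem}

Fix $\varnothing\ne U\subsetneq W$. Let $L_U$ be the principal submatrix of the $\lambda$-weighted Laplacian indexed by $W\sm U$. It is positive definite. Let $g_U$ be its inverse, padded with zeros to a $W\times W$ matrix. For $v\notin U$ with $U\cup\{v\}\ne W$, the Schur complement formula gives
\begin{equation}\label{eq:schur}
g_{U\cup\{v\}}=g_U-\frac{g_U(\cdot,v)\,g_U(v,\cdot)}{g_U(v,v)}\,.
\end{equation}
Hence $g_U$ decreases in the semidefinite order as $U$ grows.

For $a\in\delta(U)$, let $\bar a$ be the endnode of $a$ outside $U$. Define two matrices indexed by $\delta(U)$:
\[
M_U(a,b):=\lambda(a)\,g_U(\bar a,\bar b),\qquad
K_U(a,b):=\sqrt{\lambda(a)\lambda(b)}\;g_U(\bar a,\bar b)\,.
\]
For every $A\subseteq\delta(U)$, the matrices $M_U[A]$ and $K_U[A]$ are similar.

Let $T$ be a spanning tree of $G/U$. For $b\in\delta(U)$, let $f_T(b)\in\delta(U)$ be the last edge of the path in $T$ from $\bar b$ to the shrunk node. Let $P_T$ be the matrix of this map: $P_T(a,b)=1$ if $a=f_T(b)$, and $P_T(a,b)=0$ otherwise.

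The following identity is a form of the all-minors matrix-tree theorem~\cite{Chaiken}, and of the mean projection theorem of~\cite{KL}. We include the short proof.

\begin{lem}\label{lem:det}
If $T$ is a $\lambda$-tree of $G/U$, then $\Ex\det(I+P_TX)=\det(I+M_UX)$ for every matrix $X$ indexed by $\delta(U)$.
\end{lem}

\begin{proof}
Let $B$ be a signed node-edge incidence matrix of $G/U$ without the row of the shrunk node. Choose the signs so that the column of $a\in\delta(U)$ is the unit vector of $\bar a$. Let $\Lambda$ be the diagonal matrix of the weights, so that $L_U=B\Lambda B^\top$. Pad $X$ with zeros so that it is indexed by all edges of $G/U$.

Let a subscript $T$ select the columns in $T$. A square submatrix $B_T$ has determinant $\pm1$ if $T$ is a spanning tree, and $0$ otherwise. By the Cauchy--Binet formula,
\[
\det\big(B(I+X)\Lambda B^\top\big)=\sum_T\Big(\prod_{e\in T}\lambda(e)\Big)\det\big(I+B_T^{-1}BX_T\big)\,,
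\]
where $T$ ranges over the spanning trees. Let $\Pi_T$ be the square matrix obtained from $B_T^{-1}B$ by adding zero rows for the edges outside $T$. The determinant in the sum equals $\det(I+\Pi_TX)$. Column $b$ of $\Pi_T$ is the signed characteristic vector of the path in $T$ between the ends of $b$, so $\Pi_T[\delta(U)]=P_T$. As $X$ is supported on $\delta(U)\times\delta(U)$, this determinant is $\det(I+P_TX)$.

The left-hand side equals $\det L_U\cdot\det(I+\Lambda B^\top L_U^{-1}BX)=\det L_U\cdot\det(I+M_UX)$. The case $X=0$ shows that $\det L_U$ is the total weight of all spanning trees.
\end{proof}

Parts (i) and (ii) of the next lemma are well-known consequences of the transfer current theorem~\cite{BP}. Part (iii) concerns two trees.

\begin{lem}\label{lem:kernel}
Let $T,T_1,T_2$ be independent $\lambda$-trees of $G/U$, and let $A\subseteq\delta(U)$.
\begin{enumerate}[(i)]
\item $\Ex\,s^{|T\cap A|}=\det(I+(s-1)K_U[A])$ as polynomials in $s$.
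\item The eigenvalues of $K_U$ lie in $[0,1]$, and the largest is $1$.
\item The matrix $P_{T_1}[A]\,P_{T_2}[A]$ is nilpotent with probability $\det(I-K_U[A]^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $X$ be diagonal, with entries $s-1$ on $A$ and $0$ elsewhere. The rows of $P_T$ outside $T$ vanish, and $P_T[T\cap\delta(U)]$ is an identity matrix. So $\det(I+P_TX)=s^{|T\cap A|}$, and Lemma~\ref{lem:det} applies.

(ii) In the notation of the previous proof, $K_U$ is a principal submatrix of the orthogonal projection $\Lambda^{1/2}B^\top L_U^{-1}B\Lambda^{1/2}$. Since $T$ always meets $\delta(U)$, part (i) with $s=0$ gives $\det(I-K_U)=0$.

(iii) The product $P:=P_{T_1}[A]P_{T_2}[A]$ is the matrix of a partial map from $A$ to $A$. If this map has a cycle, then $1$ is an eigenvalue of $P$. Otherwise $P$ is nilpotent. Thus $\det(I-P)$ is the indicator of nilpotency. Apply Lemma~\ref{lem:det} first to $T_1$ and then to $T_2$, both times with $X$ supported on $A\times A$:
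\[
\Ex\det(I-P)=\Ex\det\big(I-M_U[A]P_{T_2}[A]\big)=\Ex\det\big(I-P_{T_2}[A]M_U[A]\big)=\det\big(I-M_U[A]^2\big).\qedhere
\]
\end{proof}

\section{Cuts shared by two random trees}\label{sec:shared}

We now assume the hypotheses of Theorem~\ref{thm:shared}. Let $T$ be a $\lambda$-tree of $G$, and put $z(e):=\Prob(e\in T)$. Let $\mathcal S$ be the family of nonempty subsets of $W\sm R$. For $S\in\mathcal S$ and $e\in\delta(S)$, define
\begin{align*}
p(S)&:=\Prob\big(|T\cap\delta(S)|=1\big), & p(S,e)&:=\Prob\big(T\cap\delta(S)=\{e\}\big),\\
c(S)&:=\Prob\big(T[S]\text{ is connected}\big), & c(S,e)&:=\Prob\big(T[S]\text{ is connected}\mid e\in T\big).
\end{align*}
All these numbers are positive, since $G$ is complete. The set $S$ is shared with probability $p(S)^2$.

\subsection{The spectrum of a cut}

Fix $S\in\mathcal S$ and let $m:=|\delta(S)|-1$. Denote the eigenvalues of $K_S$ by $1=\nu_0\ge\nu_1\ge\dots\ge\nu_m$, and put $N(S):=\nu_1+\dots+\nu_m$.

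Let $e=uv\in\delta(S)$ with $u\in S$. Since $|R|\ge2$, we have $S\cup\{v\}\ne W$. Put
\[
A(S,e):=\delta(S)\sm\delta(\{v\})\ \subseteq\ \delta(S\cup\{v\})\,.
\]
Let $K_{S,e}$ be the matrix $K_{S\cup\{v\}}[A(S,e)]$, padded with zeros so that it is indexed by $\delta(S)$. Its row $e$ vanishes, so its eigenvalues can be written as $1\ge\sigma_1\ge\dots\ge\sigma_m\ge\sigma_{m+1}=0$. We put $t(S,e):=\sigma_1$. By~\eqref{eq:schur}, $K_S-K_{S,e}$ is positive semidefinite of rank one. Eigenvalue interlacing gives
\begin{equation}\label{eq:interlace}
\sigma_i\ge\nu_i\qquad\text{for }i=1,\dots,m\,.
\end{equation}
We suppress the dependence of $\nu_i$ on $S$ and of $\sigma_i$ on $S$ and $e$. Products run over $i=1,\dots,m$ unless indicated otherwise.

If $T$ crosses $\delta(S)$ only once, then $T[S]$ is connected. If $T[S]$ is connected and $e\in T$, then $T[S\cup\{v\}]$ is connected, and $T\cap\delta(S)=\{e\}$ holds exactly when $T$ avoids $A(S,e)$. Remark~\ref{rem:condition} and Lemma~\ref{lem:kernel}.(i) therefore give
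\begin{equation}\label{eq:p}
p(S)=c(S)\prod(1-\nu_i),\qquad p(S,e)=z(e)\,c(S,e)\prod(1-\sigma_i)\,.
\end{equation}

The next lemma is the only place where the degree hypothesis is used.

\begin{lem}\label{lem:mass}
For every $S\in\mathcal S$ we have $N(S)\ge1$ and
\[
\sum_{e\in\delta(S)}p(S,e)\,c(S,e)\ge\frac{p(S)\,c(S)}{N(S)}\,.
\]
\end{lem}

\begin{proof}
For $e\notin E(S)$, let $y(e):=\Prob(e\in T\mid T[S]\text{ is connected})$. Then $0<y(e)\le z(e)$ by Remark~\ref{rem:condition}. Counting tree edges gives
\[
d:=\sum_{e\notin E(S)}\big(z(e)-y(e)\big)=|S|-1-z(E(S))\,.
\]
Hence $d':=z(\delta(S))-y(\delta(S))$ satisfies $0\le d'\le d$. Summing the expected degrees over $S$ gives $z(\delta(S))\ge2|S|-2z(E(S))=2+2d$. By Lemma~\ref{lem:kernel}.(i), the trace of $K_S$ is $y(\delta(S))$. So
\[
N(S)=y(\delta(S))-1\ge1+2d-d'\ge1+d'\,.
\]

The numbers $\pi(e):=p(S,e)/p(S)$ form a probability distribution on $\delta(S)$. We have $z(e)c(S,e)=c(S)y(e)$, so \eqref{eq:interlace} and~\eqref{eq:p} yield $\pi(e)\le y(e)$. Consequently,
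\[
\sum_{e\in\delta(S)}\pi(e)\frac{z(e)}{y(e)}=1+\sum_{e\in\delta(S)}\frac{\pi(e)}{y(e)}\big(z(e)-y(e)\big)\le1+d'\le N(S)\,.
\]
By Jensen's inequality, $\sum_e\pi(e)y(e)/z(e)\ge1/N(S)$. It remains to multiply by $p(S)c(S)$.
\end{proof}

\subsection{A packing inequality}

We first relate the two sides of an edge.

\begin{lem}\label{lem:two-sides}
Let $e=uv$, and let $S,S'\in\mathcal S$ be disjoint sets with $u\in S$ and $v\in S'$. Then $t(S,e)+t(S',e)\ge1$.
\end{lem}

\begin{proof}
The set $U:=S\cup S'$ avoids $R$, so $U\ne W$. Partition $\delta(U)$ into $C:=\delta(U)\cap\delta(S)$ and $C':=\delta(U)\cap\delta(S')$. Write $K_U=Z^\top Z$. Splitting the columns of $Z$ gives $ZZ^\top=Z_CZ_C^\top+Z_{C'}Z_{C'}^\top$. Hence the spectral norms satisfy
\[
1=\|K_U\|\le\|K_U[C]\|+\|K_U[C']\|\,.
\]
Since $S\cup\{v\}\subseteq U$, we have $g_U\preceq g_{S\cup\{v\}}$ and so $K_U[C]\preceq K_{S,e}[C]$. Thus $\|K_U[C]\|\le t(S,e)$. In the same way, $\|K_U[C']\|\le t(S',e)$.
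\end{proof}

Each edge will divide one unit of credit between its two sides according to the function
\[
\psi(t):=\begin{cases}
11/20&\text{if }0\le t\le1/4,\\
(3-t)/5&\text{if }1/4\le t\le3/4,\\
9/20&\text{if }3/4\le t\le1.
\end{cases}
\]
It is nonincreasing and satisfies $\psi(t)+\psi(1-t)=1$. Hence $\psi(t)+\psi(t')\le1$ whenever $t+t'\ge1$. For $S\in\mathcal S$ and $e\in\delta(S)$, define
\[
\varphi(S,e):=c(S,e)^2\Big(\psi(\sigma_1)\prod(1-\sigma_i^2)+\big(1-\psi(\sigma_1)\big)\prod(1-\sigma_i)^2\Big)\,.
\]

\begin{lem}[Packing lemma]\label{lem:packing}
Every edge $e$ satisfies $\displaystyle\sum_{S\in\mathcal S:\ e\in\delta(S)}\varphi(S,e)\le1$.
\end{lem}

\begin{proof}
In this proof $T_1$ and $T_2$ are independent $\lambda$-trees, each \emph{conditioned to contain $e$}. Call a node set \emph{common} if it induces a connected subgraph in both trees.

Let $S\in\mathcal S$ with $e=uv\in\delta(S)$, and name the ends of $e$ so that $u\in S$. Put $U:=S\cup\{v\}$ and $A:=A(S,e)$. If $S$ is common, then $T_1$ and $T_2$ yield spanning trees $T_1'$ and $T_2'$ of $G/U$. By Remark~\ref{rem:condition}, given that $S$ is common, these are independent $\lambda$-trees. We say that $S$ is
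\begin{itemize}
\item \emph{closed} if $S$ is common and $P_{T_1'}[A]\,P_{T_2'}[A]$ is nilpotent;
\item \emph{pendant} if $T_1\cap\delta(S)=T_2\cap\delta(S)=\{e\}$.
\end{itemize}
A pendant set is closed, since both matrices are then zero. By Lemma~\ref{lem:kernel},
\[
\Prob(S\text{ is closed})=c(S,e)^2\prod(1-\sigma_i^2),\qquad
\Prob(S\text{ is pendant})=c(S,e)^2\prod(1-\sigma_i)^2\,.
\]

\begin{claim*}
If $S$ is closed, then $S$ contains every common set $Y$ with $u\in Y$ and $v\notin Y$.
\end{claim*}

\begin{proof}
The set $S\cup Y$ is common and avoids $v$. Suppose that $Y\not\subseteq S$. Then the set $A'$ of edges between $S$ and $Y\sm S$ is a nonempty subset of $A$. For $b\in A'$, the path in $T_i$ from $\bar b$ to $u$ stays inside $S\cup Y$. It therefore enters $U$ through an edge of $A'$. So both $f_{T_1'}$ and $f_{T_2'}$ map $A'$ into itself, which contradicts nilpotency.
\end{proof}

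By the claim, each end of $e$ lies in at most one closed set. Give credit $1$ to a pendant set, credit $\psi(t(S,e))$ to a closed set $S$ that is not pendant, and no credit to other sets. The expected credit of $S$ is $\varphi(S,e)$. So it suffices to show that the total credit is always at most $1$.

This is clear unless there are two closed sets, $S\ni u$ and $S'\ni v$. In that case neither is pendant. Indeed, if $S'$ were pendant, then $W\sm S'$ would be a common set containing $u$ and not $v$. The claim would give $R\subseteq W\sm S'\subseteq S$, contrary to $S\in\mathcal S$. The same argument applies to $S$. Finally, $S$ and $S'$ lie in different components of $T_1-e$, so they are disjoint. By Lemma~\ref{lem:two-sides}, the total credit is $\psi(t(S,e))+\psi(t(S',e))\le1$.
\end{proof}

\subsection{An inequality for eigenvalues}

Put $\alpha(t):=\psi(t)(1+t)$ and $\beta(t):=(1-\psi(t))(1-t)$. Note that $\alpha(t)-\beta(t)=2\psi(t)-1+t\ge0$ on $[0,1]$.

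\begin{lem}\label{lem:calculus}
If $0\le t\le1$ and $1-t\le y\le1$, then $\alpha(t)\,\eu^{2y}+\beta(t)\ge\frac92y$.
\end{lem}

\begin{proof}
\emph{Case 1: $t\ge1/2$.} On each of the intervals $[\frac12,\frac34]$ and $[\frac34,1]$, the functions $\alpha$ and $\beta+\frac94$ are positive and concave. Their product is log-concave there, so it is smallest at an endpoint. Its values at $\frac12$, $\frac34$ and $1$ are $\frac{15}8$, $\frac{12033}{6400}$ and $\frac{81}{40}$. Hence $\alpha\cdot(\beta+\frac94)\ge\frac{15}8>\frac{81}{16\eu}$. Minimizing over all real $y$ and using $\ln s\le s-1$, we get
\[
\alpha\,\eu^{2y}-\frac92y\ \ge\ -\frac94\ln\frac9{4\eu\alpha}\ \ge\ \frac94-\frac{81}{16\eu\alpha}\ \ge\ -\beta\,.
\]

\emph{Case 2: $t\le1/2$.} Here $\eu^{2y}\ge\eu$. On $[0,\frac12]$ the slope of $\alpha$ is at least $\frac15$ and that of $\beta$ is at least $-\frac9{20}$. Since $\frac\eu5>\frac9{20}$, the left-hand side increases with $t$, and we may assume $t=1-y$. With $h:=2y-1\in[0,1]$, the inequality becomes
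\[
\psi\Big(\frac{1-h}2\Big)\big(\Gamma(h)-1\big)\ge\frac72,\qquad\text{where}\quad\Gamma(h):=\frac{3-h}{1+h}\,\eu^{1+h}\,.
\]
We have $\Gamma'/\Gamma=1-\frac4{(3-h)(1+h)}\le0$, so $\Gamma(h)\ge\Gamma(1)=\eu^2$. This settles $h\ge\frac12$, because $\frac{11}{20}(\eu^2-1)>3.51$.

For $h\le\frac12$ we have $\psi(\frac{1-h}2)=\frac{5+h}{10}$, and we must show that
\[
(3-h)(5+h)\,\eu^{1+h}-(1+h)(40+h)\ge0\,.
\]
From $\eu^h\ge1+h+\frac{h^2}2+\frac{h^3}6$ we obtain
\[
(3-h)(5+h)\,\eu^h\ge15+13h+\tfrac92h^2+h^3\big(\tfrac12-\tfrac56h-\tfrac16h^2\big)\ge15+13h+\tfrac92h^2\,.
\]
As $\eu>2.718$, the difference in question is at least $0.77-5.666\,h+11.231\,h^2$. This quadratic is positive, since $5.666^2<33<4\cdot0.77\cdot11.231$.
\end{proof}

\begin{lem}\label{lem:eigen}
For every $S\in\mathcal S$ and $e\in\delta(S)$,
\[
\psi(\sigma_1)\prod(1+\sigma_i)+\big(1-\psi(\sigma_1)\big)\prod(1-\sigma_i)\ \ge\ \frac92\,N(S)\prod(1-\nu_i)\,.
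\]
\end{lem}

\begin{proof}
Write $N:=N(S)$, $\alpha:=\alpha(\sigma_1)$ and $\beta:=\beta(\sigma_1)$. The left-hand side equals
\[
\alpha\prod_{i\ge2}(1+\sigma_i)+\beta\prod_{i\ge2}(1-\sigma_i)\,.
\]
Because $\alpha\ge\beta\ge0$, this is nondecreasing in each of $\sigma_2,\dots,\sigma_m\in[0,1]$. By~\eqref{eq:interlace} we may replace $\sigma_i$ with $\nu_i$ for $i\ge2$. Since $1+\nu\ge(1-\nu)\eu^{2\nu}$ on $[0,1]$, the result is at least
\[
\big(\alpha\,\eu^{2(N-\nu_1)}+\beta\big)\prod_{i\ge2}(1-\nu_i)\,.
\]
Let $y:=1-\nu_1$, so that $1-\sigma_1\le y\le1$. We have $N\ge1$ by Lemma~\ref{lem:mass}, and also $\eu^{2(N-1)}\ge2N-1$ and $\alpha\eu^{2y}\ge\beta$. Therefore
\[
\alpha\,\eu^{2(N-\nu_1)}+\beta\ \ge\ (2N-1)\,\alpha\,\eu^{2y}+\beta\ \ge\ N\big(\alpha\,\eu^{2y}+\beta\big)\ \ge\ \frac92N(1-\nu_1)\,,
\]
where the last step is Lemma~\ref{lem:calculus}.
\end{proof}

\subsection{Charging cuts to edges}

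\begin{proof}[Proof of Theorem~\ref{thm:shared}]
Let $S\in\mathcal S$. By~\eqref{eq:p}, the product $z(e)\varphi(S,e)$ equals $p(S,e)c(S,e)$ times the left-hand side of Lemma~\ref{lem:eigen}. Using that lemma, then Lemma~\ref{lem:mass}, and then~\eqref{eq:p} again, we find
\begin{align*}
\sum_{e\in\delta(S)}z(e)\varphi(S,e)&\ge\frac92\,N(S)\prod(1-\nu_i)\sum_{e\in\delta(S)}p(S,e)c(S,e)\\
&\ge\frac92\,p(S)\,c(S)\prod(1-\nu_i)=\frac92\,p(S)^2\,.
\end{align*}
Together with Lemma~\ref{lem:packing}, this gives
\[
\sum_{S\in\mathcal S}p(S)^2\min_{e\in\delta(S)}w(e)\ \le\ \frac29\sum_{S\in\mathcal S}\ \sum_{e\in\delta(S)}w(e)z(e)\varphi(S,e)\ \le\ \frac29\sum_{e\in E}w(e)z(e)\,.\qedhere
\]
\end{proof}

\section{Graphs with two disjoint spanning trees}\label{sec:cover}

Call a graph \emph{rigid} if it has two edge-disjoint spanning trees, and \emph{good} if it is rigid and $3$-edge-connected. A node set is rigid if it induces a rigid subgraph. A \emph{cover} of a graph is a random $2$-edge-connected spanning subgraph that contains each edge with probability $2/3$. We have to show that every good graph has a cover.

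Shrinking a node set preserves rigidity and goodness. Conversely, if $D[X]$ and $D/X$ are rigid, then so is $D$. By a theorem of Nash-Williams~\cite{NW}, a graph is a union of two forests if and only if $|E(Y)|\le2|Y|-2$ for all nonempty node sets $Y$. This has the following consequences.

\begin{rem}\label{rem:rigid}
A graph with $n$ nodes and $2n-2$ edges in which $|E(Y)|\le2|Y|-2$ for all nonempty $Y$ is rigid. In any graph, a set $Y$ with $|Y|\ge2$ and $|E(Y)|\ge2|Y|-2$ contains a rigid set of at least two nodes, namely an inclusionwise minimal subset satisfying these two inequalities.
\end{rem}

\begin{rem}\label{rem:union}
If $D/X$ and some spanning subgraph of $D[X]$ have covers, then $D$ has a cover. Indeed, take the union of the two covers, and add each edge that belongs to neither graph with probability $2/3$.
\end{rem}

\subsection{Properties of a smallest counterexample}

Suppose that some good graph has no cover, and let $D=(V,E)$ be one with as few nodes as possible. Clearly $|V|\ge2$.

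\begin{lem}\label{lem:basic}
\begin{enumerate}[(i)]
\item No set $X$ with $2\le|X|<|V|$ induces a good graph.
\item If $|\delta(S)|=3$, then $|S|=1$ or $|\overline S|=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from Remark~\ref{rem:union} and the choice of $D$.

If (ii) fails, then $D/S$ and $D/\overline S$ have covers. Each contains at least two edges of $\delta(S)$, and two on average. So each contains exactly two, and each of the three choices has probability $1/3$. Couple the covers so that they agree on $\delta(S)$, and let $H$ be their union. Every component of $H[S]$ sends at least two edges of $H$ to $\overline S$, so $H[S]$ is connected. The same holds for $H[\overline S]$. Thus a cut that splits both $S$ and $\overline S$ contains at least two edges of $H$. Any other cut is a cut of $D/S$ or of $D/\overline S$. So $H$ is a cover of $D$, a contradiction.
\end{proof}

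A \emph{doubled tree} is obtained from a tree, possibly with a single node, by replacing every edge with a \emph{pair} of parallel edges. Doubled paths are defined in the same way.

\begin{lem}\label{lem:doubled}
\begin{enumerate}[(i)]
\item Every doubled tree contained in $D$ is an induced subgraph.
\item Any two edges that join the same two node-disjoint doubled trees of $D$ are parallel.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Otherwise $D$ contains a doubled path and a further edge $f$ joining its ends. This subgraph has a cover: with probability $2/3$ take $f$ and a uniformly random edge of each pair, and with probability $1/3$ take both edges of each pair. Remark~\ref{rem:union} gives a contradiction.

(ii) Suppose that $f_1$ and $f_2$ are two such edges and are not parallel. In each of the two doubled trees, take the doubled path between the ends of $f_1$ and $f_2$. These paths are induced by (i), and at least one contains a pair. Shrinking each path to a node gives a smaller good graph, in which $f_1$ and $f_2$ are parallel. Let $H'$ be a cover of it, and put $j:=|H'\cap\{f_1,f_2\}|$. Then $\Ex\,j=4/3$.

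Let $H_0$ consist of $H'\sm\{f_1,f_2\}$ and one \emph{chosen} edge from each pair of the two paths, picked uniformly and independently. We extend $H_0$ to a subgraph $H$ of $D$. If $j=2$, we add $f_1$ and $f_2$. If $j=0$, we add the second edge of every pair.

If $j=1$, then $H_0$ is connected, since $H'$ is $2$-edge-connected. The chosen edges form a cycle with $f_1$ and $f_2$. If a chosen edge $g$ is a bridge of $H_0$, then this cycle crosses the corresponding cut a second time, necessarily in $f_1$ or $f_2$. So for every chosen edge $g$ we can fix $i(g)\in\{1,2\}$ such that $g$ lies on a cycle of $H_0+f_{i(g)}$. We pick $i\in\{1,2\}$ uniformly and add $f_i$. For each $g$ with $i(g)\ne i$, we also add the second edge of its pair.

In all three cases, every chosen edge lies on a cycle of $H$, and shrinking the paths turns $H$ into $H'$ up to an exchange of $f_1$ and $f_2$. Hence $H$ is $2$-edge-connected. Given $H'$ and the chosen edges, each $f_i$ is added with probability $j/2$, and each second edge with probability $1-j/2$. So $f_i\in H$ has probability $\frac23$, and an edge of a pair is in $H$ with probability $\frac12+\frac12\cdot\frac13=\frac23$. Thus $H$ is a cover of $D$, a contradiction.
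\end{proof}

The \emph{clusters} of $D$ are the node sets of the components of the graph on $V$ in which two nodes are adjacent when $D$ has at least two edges between them. By Lemma~\ref{lem:doubled}.(i), each cluster induces a doubled tree. Let $Q$ be obtained from $D$ by shrinking all clusters, and let $q$ be its number of nodes.

\begin{lem}\label{lem:quotient}
The graph $Q$ is simple, has $q\ge4$ nodes and $2q-2$ edges, and has a node of degree $3$. Every set $Y$ of nodes of $Q$ with $2\le|Y|<q$ spans at most $2|Y|-3$ edges.
\end{lem}

\begin{proof}
Being $3$-edge-connected, $D$ is not a doubled tree. So $q\ge2$. By Lemma~\ref{lem:doubled}.(ii), $Q$ is simple. It is also $3$-edge-connected, and therefore $q\ge4$.

We show by induction on $|X|$ that every rigid set $X\subsetneq V$ induces a doubled tree. Let $|X|\ge2$. By Lemma~\ref{lem:basic}.(i), $D[X]$ has a cut with two edges. Each of two disjoint spanning trees of $D[X]$ crosses this cut once, so both sides are rigid. By induction they induce doubled trees, and by Lemma~\ref{lem:doubled}.(ii) the two edges are parallel. This completes the induction.

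Thus every rigid set $X\subsetneq V$ lies in one cluster. The preimage of a rigid set of $Q$ is rigid in $D$, so $Q$ has no rigid set $Y$ with $2\le|Y|<q$. The last assertion of the lemma now follows from Remark~\ref{rem:rigid}.

Let $h\ge3$ be the minimum degree of $Q$. Deleting a node of degree $h$ shows that
\[
hq/2\le|E(Q)|\le2(q-1)-3+h\,.
\]
This gives $(h-4)(q-2)\le-2$. Hence $h=3$ and $|E(Q)|\le2q-2$. Equality holds because $Q$ is rigid.
\end{proof}

\subsection{Nodes of degree $3$}

\begin{lem}\label{lem:cubic}
Every node of degree $3$ in $D$ forms a cluster by itself, and has at least two neighbors of degree $3$.
\end{lem}

\begin{proof}
Suppose that a node $v$ of degree $3$ violates the statement, and let $a,b,c$ be its edges. Let $D_a$ be obtained from $D-v$ by joining the other ends of $b$ and $c$ with a new edge. Define $D_b$ in the same way, using $a$ and $c$. We first label the edges so that the other ends of $a$ and $b$ have degree at least $4$ in $D$, and $D_a$ and $D_b$ are rigid.\medskip

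\noindent\emph{Case 1: $\{v\}$ is not a cluster.} Let $a,b$ be a pair, joining $v$ to a node $u$. By Lemma~\ref{lem:doubled}.(i), $c$ does not end at $u$. Since $|\delta(\{u,v\})|\ge3$, the degree of $u$ is at least $4$. Both $D_a$ and $D_b$ are isomorphic to $D/\{u,v\}$, which is rigid.\medskip

\noindent\emph{Case 2: $\{v\}$ is a cluster.} Then $v$ has three neighbors, in distinct clusters, and at least two of them have degree at least $4$. Let $a$ and $b$ lead to two such neighbors. Shrinking the other clusters of $D$ turns $D_a$ into $Q-v$ plus one edge. This graph has $2(q-1)-2$ edges, and it is rigid by Lemma~\ref{lem:quotient} and Remark~\ref{rem:rigid}. Hence $D_a$ is rigid, and so is $D_b$.\medskip

Next we check that $D_a$ is $3$-edge-connected. Suppose that a bipartition of its nodes is crossed by at most two edges. If the new edge crosses it, put $v$ on the side containing the other end of $a$. This gives a cut of $D$ with at most two edges, which is impossible. Otherwise put $v$ on the side containing the new edge. The resulting cut of $D$ must have exactly three edges, one of which is $a$. The side of $v$ has at least two nodes. By Lemma~\ref{lem:basic}.(ii), the other side is just the other end of $a$, which then has degree $3$, a contradiction. The same argument applies to $D_b$.

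So $D_a$ and $D_b$ have covers. Choose one of the two graphs uniformly, and draw $H'$ from its cover. If $H'$ contains the new edge, replace it with the two edges at $v$ that it stands for. Otherwise add $a$ and $b$. Both operations preserve $2$-edge-connectivity. The set of edges used at $v$ is $\{b,c\}$, $\{a,c\}$ or $\{a,b\}$, each with probability $1/3$. We have obtained a cover of $D$, a contradiction.
\end{proof}

\subsection{Final analysis}

An edge set is \emph{even} if every node has even degree in it. We need the following known fact, compare~\cite{BJJ}.

\begin{lem}\label{lem:even}
Every $2$-edge-connected graph has a random even edge set that contains each edge with probability $2/3$.
\end{lem}

\begin{proof}
By a theorem of Edmonds and Johnson (see~\cite[Chapter~29]{Schrijver}), the convex hull of the characteristic vectors of even sets is described by $0\le y\le1$ and
\[
y(\delta(S)\sm F)+\sum_{e\in F}(1-y(e))\ge1\qquad\text{for all }S\text{ and all }F\subseteq\delta(S)\text{ with }|F|\text{ odd}.
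\]
The constant vector $2/3$ satisfies these inequalities, because $|F|\ge3$ or $\delta(S)\sm F\ne\varnothing$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $D$ be a smallest counterexample, as above. By Lemmas~\ref{lem:quotient} and~\ref{lem:basic}.(ii), $D$ has a node of degree $3$. By Lemma~\ref{lem:cubic}, the nodes of degree $3$ are singleton clusters and induce a simple graph of minimum degree at least $2$. Let $C$ be a chordless cycle of this graph, and let $\ell$ be its length. Each node of $C$ has exactly one edge leaving $V(C)$, which we call a \emph{spoke}. The graph $Q-V(C)$ has $q-\ell\ge1$ nodes and $2(q-\ell)-2$ edges. By Lemma~\ref{lem:quotient} it is a single node. So $D$ consists of $C$, the spokes, and a doubled tree on $X:=V\sm V(C)$.

If $|X|\ge2$, then all nodes of $X$ have degree at least $4$ by Lemma~\ref{lem:cubic}, so each leaf of the doubled tree has at least two spokes. If $|X|=1$, its node has at least three. In both cases we can choose two spokes $s_1,s_2$ with a common end $u\in X$. Form a graph $D^*$ as follows: replace each pair with a single edge, add a new node $u'$ and an edge $uu'$, and move the ends of $s_1$ and $s_2$ from $u$ to $u'$. Then $X\cup\{u'\}$ induces a tree in $D^*$, and each of its leaves has a spoke. Hence $D^*$ is $2$-edge-connected.

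Let $Z$ be a random even set of $D^*$ as in Lemma~\ref{lem:even}. A node of degree $3$ in $D^*$ has degree $0$ or $2$ in $Z$, with mean $2$. So it always has degree $2$. This applies to the nodes of $C$ and to $u'$. In particular, $Z$ contains $s_1$ or $s_2$, and so $Z$ does not contain all edges of $C$.

Define a subgraph $H$ of $D$ as follows. On $C$ and on the spokes, $H$ agrees with $Z$. From each pair, $H$ takes a uniformly random edge if the corresponding edge of $D^*$ is in $Z$, and both edges otherwise. Every edge of $D$ is in $H$ with probability $2/3$, and all degrees of $H$ are even. The graph $H[X]$ is connected. The components of $H[V(C)]$ are paths, and the spokes at their ends belong to $H$. Thus $H$ is connected and even, hence $2$-edge-connected. So $D$ has a cover, and this contradiction proves existence.\medskip

The proof is a recursive sampling procedure: apply the first reduction of Lemmas~\ref{lem:basic}, \ref{lem:doubled} and~\ref{lem:cubic} that is available, and use the construction above if none is. Each step takes polynomial time. To find a set $X$ as in Lemma~\ref{lem:basic}.(i), try each graph $D-v$, and repeatedly split it along cuts with at most two edges or into its maximal rigid subgraphs, which are found by matroid union. Neither operation splits a good subgraph. The other reductions are found by enumerating triples of edges and inspecting the clusters. The distribution of Lemma~\ref{lem:even} can be computed because linear optimization over even sets takes polynomial time~\cite{GLS,Schrijver}.

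In Lemma~\ref{lem:cubic} we recurse only on the graph that was chosen. In Lemma~\ref{lem:basic}.(ii) we sample once from the larger of the two graphs, and then from the smaller one until the samples agree on $\delta(S)$. This takes three attempts on average. By induction, a graph with $n$ nodes causes at most $(n-1)^4$ nontrivial calls in expectation. Indeed, let the two graphs in Lemma~\ref{lem:basic} have $a+1$ and $b+1$ nodes, with $a\le b$. In part (i), $n-1=a+b$ and $1+a^4+b^4\le(a+b)^4$. In part (ii), $a\ge2$ and $n-1=a+b-1\ge b+a/2$, and $(b+a/2)^4\ge b^4+4a^4\ge1+3a^4+b^4$. The other reductions make one call on a smaller graph. No call increases the number of edges.
\end{proof}

\section{Integrality gaps}\label{sec:gaps}

Let $G=(V,E)$ be connected, with costs $w\ge0$ and $n:=|V|$. The case $n=2$ is trivial, so let $n\ge3$. We replace $G$ with the complete graph on $V$ and $w$ with the shortest-path distances. Replacing edges with shortest paths preserves costs and does not decrease any cut, so this changes neither $\LP$ nor the optimum of $k$-ECSM. We use two known results.
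\begin{itemize}
\item For metric costs, $\LP$ is attained by a point $x\in\subtour{G}$ with $x(\delta(\{v\}))=2$ for all $v\in V$~\cite{GB}. Such a point can be computed in polynomial time.
\item Given a positive vector $z^*$ in the spanning tree polytope of a graph and $\eta'>0$, one can compute positive weights $\lambda$ such that a $\lambda$-tree contains each edge $e$ with probability at most $(1+\eta')z^*(e)$. The running time is polynomial in the input size and $1/\eta'$~\cite{AGMOS}.
\end{itemize}
Given $\lambda$, a $\lambda$-tree can be sampled in polynomial time with the matrix-tree theorem.

Fix $r\in V$. Similarly to~\cite{KKOZ}, we add copies $r'$ and $r''$ of $r$, at distance $0$ from $r$. Put $W:=V\cup\{r',r''\}$ and $R:=\{r,r',r''\}$.

\begin{lem}\label{lem:weights}
For $0<\varepsilon\le1$, one can compute in time polynomial in the input size and $1/\varepsilon$ positive weights $\lambda$ on the complete graph on $W$ with the following property: a $\lambda$-tree has expected cost at most $(1+\varepsilon)\LP$, and expected degree at least $2$ at every node outside $R$.
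\end{lem}

\begin{proof}
Let $x$ be an optimal point with all degrees $2$. Then $x(E(S))=|S|-x(\delta(S))/2\le|S|-1$ for all nonempty $S\subseteq V\sm\{r\}$, with equality for $S=V\sm\{r\}$. By Edmonds' description of the spanning tree polytope, some random spanning tree on $V\sm\{r\}$ contains each edge $e$ within this set with probability $x(e)$. Join each of $r$ and $r'$ to one node of this tree, choosing $v$ with probability $x(rv)/2$, and add the edge $rr''$. Let $z^0$ be the vector of edge probabilities of the resulting tree on $W$. It has cost $\LP$, and degree $2$ at every node outside $R$.

Let $z^1$ be the vector of edge probabilities of a random spanning star on $W$. Its center is each node outside $R$ with probability $\frac2{2n-1}$, and each node of $R$ with probability $\frac1{3(2n-1)}$. Then $z^1$ is positive and has degree $2+\frac1{2n-1}$ outside $R$. Every distance is at most $\LP/2$, since $x$ supports a flow of value $2$ between any two nodes. So $z^1$ has cost at most $\frac{n+1}2\LP\le n\,\LP$.

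Put $\eta:=\frac\varepsilon{3n}$ and $\eta':=\frac\eta{2n(n+1)}$, and compute $\lambda$ for $z^*:=(1-\eta)z^0+\eta z^1$. Let $z\le(1+\eta')z^*$ be the edge probabilities of a $\lambda$-tree. The entries of $z$ and of $z^*$ both sum to $n+1$. Hence, for $v\notin R$,
\[
z(\delta(\{v\}))\ge z^*(\delta(\{v\}))-\eta'(n+1)=2+\frac\eta{2n-1}-\frac\eta{2n}\ge2\,.
\]
Moreover, $\inp wz\le(1+\eta')(1+n\eta)\LP\le(1+\varepsilon)\LP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Draw independent $\lambda$-trees $T_1,T_2$ with the weights of Lemma~\ref{lem:weights}. Let $F_{12}$ be a multiset consisting of one cheapest edge of $\delta(S)$ for each shared set $S$. The shared sets are found among the fundamental cuts of $T_1$. Let $D$ be the graph on $V$ obtained from the disjoint union of $T_1$, $T_2$ and $F_{12}$ by shrinking $R$ to $r$. By Theorem~\ref{thm:shared},
\begin{equation}\label{eq:D}
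\Ex\,w(D)\le(1+\varepsilon)\,\tfrac{20}9\,\LP\,.
\end{equation}
Each $T_i$ stays connected when $R$ is shrunk, so $D$ has two edge-disjoint spanning trees. Every cut of $D$ is given by a nonempty set $S\subseteq W\sm R$. The two trees cross it at least three times in total unless $S$ is shared, and then $F_{12}$ supplies a third edge. So $D$ is $3$-edge-connected. Theorem~\ref{thm:cover} yields a $2$-edge-connected spanning subgraph of $D$ with expected cost at most $(1+\varepsilon)\frac{40}{27}\LP$.

Letting $\varepsilon\to0$ gives $\alpha_2\le40/27$. For the original graph $G$, the integer hull of $\subtour{G}$ is a polyhedron with recession cone $\R^E_+$. If it did not contain $\frac{40}{27}x$ for some $x\in\subtour{G}$, then a nonnegative vector $w$ would separate this point from it, contrary to $\alpha_2\le40/27$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cutdom}]
The second inclusion holds by definition. Let $y\in\cuttwo{G}$. Then $\inp hy\ge2$ for every integer point $h$ of $\subtour{G}$. By Theorem~\ref{thm:main}, $\inp{x}{\frac{40}{27}y}\ge2$ for every $x\in\subtour{G}$. These inequalities and nonnegativity describe $\cut{G}$.
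\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
For $k=3$ we output $D$. The bound follows from~\eqref{eq:D}, as $\frac{20}9=\frac{40}{27}\cdot\frac32$.

For $k=4$ we add to $D$ a cheapest edge set whose odd-degree nodes are those of $D$. It costs at most $\LP/2$ by Wolsey's argument~\cite{Wolsey}. Every cut now has an even number of edges, and hence at least four. We have $\frac{20}9+\frac12=\frac{49}{36}\cdot2$.

For $k=5$ we draw three independent $\lambda$-trees, add the multisets $F_{12}$, $F_{13}$ and $F_{23}$ defined by the three pairs of trees, and shrink $R$. A cut that is crossed exactly once by at most one of the trees has at least $1+2+2$ edges. Any other cut has at least $4+1$ or $3+3$ edges. Theorem~\ref{thm:shared} bounds the expected cost, and $3+3\cdot\frac29=\frac{22}{15}\cdot\frac52$.
\end{proof}

\section{Concluding Remarks}\label{sec:concluding}

For metric costs on at least three nodes, a $2$-edge-connected spanning multisubgraph can be shortcut to a $2$-connected spanning subgraph without increasing its cost~\cite{FJ}. So the ratio $40/27+\varepsilon$ also holds for the metric $2$-connected spanning subgraph problem. The subgraphs that we construct need not be Eulerian, and we obtain no new bound for the traveling salesman problem.

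The bound $\alpha_2\le4/3$ remains open. By Theorem~\ref{thm:cover}, it would follow if there were always a $3$-edge-connected spanning multisubgraph with two edge-disjoint spanning trees and cost at most $2\,\LP$. Without the requirement on the trees, this is the multisubgraph form of the case $k=4$ of the conjecture, discussed in~\cite{FKK}, that fractional $k$-edge-connectivity can be rounded to $(k-1)$-edge-connectivity at no cost. Inequality~\eqref{eq:D} gives $\frac{20}9$ in place of $2$.

Reaching $2$ will need more than a sharper form of Theorem~\ref{thm:shared}. In a uniform spanning tree of a large complete graph, a node is a leaf with probability close to $1/\eu$, so two independent trees have about a fraction $\eu^{-2}$ of the nodes as common leaves. It would be interesting to find a coupling of the two trees that avoids shared cuts.

\end{document}
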